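\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\p}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\II}{\mathrm{II}}
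\newcommand{\ol}{\overline}

\begin{document}

\title{Structural stability of three dimensional transonic shock flows in nozzles of arbitrary cross section under perturbations of the wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the existence and local uniqueness of a transonic shock for the steady Euler system, isentropic or full, in a perturbed cylinder with an external force and in a perturbed divergent cone with or without one. The cross section is any smooth domain. The wall, the supersonic flow, the exit pressure and the force are perturbed in all three variables. No symmetry is assumed, no compatibility condition is imposed where the wall meets the shock or the exit, and no point of the shock is prescribed. The subsonic flow is H\"older continuous, but need not be $C^1$ at the foot of the shock. We show that the Bernoulli function and the entropy are nevertheless $C^{1,\al}$ up to the foot, because the shock meets the wall at a right angle. A Clebsch--Weber decomposition then reduces the problem to transport equations and one nonlocal elliptic equation in divergence form.
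\end{abstract}

\begin{center}
\begin{minipage}{5.5in}
Mathematics Subject Classifications 2020: 35L67, 35M12, 35R35, 76H05.\\
Key words: transonic shocks, perturbed nozzle wall, edge singularity, external force, Clebsch--Weber decomposition.
\end{minipage}
\end{center}

\section{Introduction and main results}

We study steady flows that pass from supersonic to subsonic speed through a shock in a three dimensional nozzle. The equations are
\begin{equation}\label{euler}
\dv(\rho\bu)=0,\qquad \dv(\rho\bu\otimes\bu)+\nabla P=\rho\nabla\Phi,\qquad \dv(\rho\bu B)=0,
\end{equation}
for the velocity $\bu$, the density $\rho$ and the entropy $S$, with a given force potential $\Phi$. The pressure, the temperature, the sound speed and the Bernoulli function are
\[
P=e^S\rho^\gamma,\quad T=\frac{P}{(\gamma-1)\rho},\quad c=\Big(\frac{\gamma P}{\rho}\Big)^{1/2},\quad B=\frac12|\bu|^2+\frac{\gamma P}{(\gamma-1)\rho}-\Phi,
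\]
where $\gamma>1$, and $M=|\bu|/c$. We treat two models together. The full model (F) is \eqref{euler}. In the isentropic model (I) one sets $S\equiv0$ and omits the last equation.

In a flat nozzle without force, a normal shock can stand at any section. Its perturbations were studied for potential flows in \cite{CF03,XY08}. For three dimensional Euler flows they were studied in \cite{C08,CY08}, with one point of the shock fixed and the exit pressure given up to a constant. Fang and Xin \cite{FX21} located the shock in almost flat plane nozzles, and Weng and Yang \cite{WY26} recently did so in a rectangular duct with a small force. A force of fixed size selects the shock position already in one dimension. The resulting shock is stable in two dimensions \cite{WY22} and under axisymmetric perturbations, including those of the wall \cite{Z24}. Our starting point is the theorem of Weng, Zhang and Zhou \cite{WZZ25}. It gives stability in model (I) under three dimensional perturbations, in a square duct with unperturbed flat walls and for data that can be reflected across these walls.

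A divergent nozzle also selects the shock position, as described by Courant and Friedrichs \cite{CF48}. Stability under perturbations of the wall was proved by Li, Xin and Yin \cite{LXY13} in two dimensions and by Weng, Xie and Xin \cite{WXX21} for axisymmetric flows. Bae and Feldman \cite{BF11} allowed arbitrary cross sections in a non-isentropic potential flow model. For the Euler system without symmetry, stability is known in a spherical shell under a condition on the background \cite{LXY16}, in a cylindrical sector \cite{WX23} and in a hemispherical shell \cite{W25}; see also \cite{WZ26}. In these domains the walls are flat or absent. To our knowledge, curved or perturbed walls have not been treated without symmetry when the shock is free and the exit pressure is prescribed. The obstacle is that the flow may be singular where the shock meets the wall (see \cite{Z58,XYY09}), and that the streamlines could carry this singularity along the wall.

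Let $E\subset\R^2$ be a bounded connected domain with $C^\infty$ boundary, and let
\[
\N=\{x=(x_1,x'):\ L_0<x_1<L_1,\ x'=(x_2,x_3)\in E\}.
\]
The reference nozzle is $\bar\Xi(\N)$. It is either the \emph{cylinder}, $\bar\Xi(x)=x$, or the \emph{cone}, $\bar\Xi(x)=x_1\mathbf s(x')$, where $L_0>0$ and $\mathbf s:\R^2\to\mathbb S^2$ is the inverse stereographic projection, as in \cite{W25}. The Euclidean metric becomes
\[
\bar g=dx_1^2+a(x_1)^2h(x')(dx_2^2+dx_3^2),\qquad (a,h)=(1,1)\ \text{ or }\ \big(x_1,\,4(1+|x'|^2)^{-2}\big).
\]

Let $\bar\Phi(x_1)$ be smooth and $\bar f=\bar\Phi'$. A \emph{background solution} consists of two smooth flows in the $x_1$ direction, with speeds $\bar u^\pm(x_1)$ and densities $\bar\rho^\pm(x_1)$, such that
\begin{equation}\label{bg}
a^2\bar\rho^\pm\bar u^\pm=\bar m>0,\qquad \bar m,\ \bar B^\pm,\ \bar S^\pm\ \text{ are constants}.
\end{equation}
The first flow is supersonic on $[L_0,L_s]$ and the second is subsonic on $[L_s,L_1]$, where $L_0<L_s<L_1$. At $L_s$ they satisfy $[\bar\rho\bar u^2+\bar P]=0$ and $[\bar P]>0$, and also $[\bar B]=0$ in model (F). Here $[f]=f^+-f^-$. It follows that $[\bar u]<0<[\bar\rho]$. Such solutions are constructed in \cite{CF48,WY22} for an interval of exit pressures $P_e=\bar P^+(L_1)$. We continue both flows by a small length $\ell$ beyond their intervals, and put
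\begin{equation}\label{Lambda}
\Lambda=\Big([\bar\rho]\,\bar f+\frac{2a'}{a}[\bar P]\Big)(L_s).
\end{equation}
Thus $\Lambda>0$ in the cylinder if $\bar f(L_s)>0$, and in the cone if $\bar f(L_s)\ge0$.

The perturbed nozzle is $\Xi(\N)$, with $\Xi$ close to $\bar\Xi$ in $C^{2,\al}$. Every wall that is a small $C^{2,\al}$ graph over the reference wall arises in this way. We regard all quantities as functions of $x$, and set
\[
g_{ij}=\p_i\Xi\cdot\p_j\Xi,\qquad u_i=\bu\cdot\p_i\Xi,\qquad \Psi=(u_1,u_2,u_3,B,S),\qquad \bar\Psi^\pm=(\bar u^\pm,0,0,\bar B^\pm,\bar S^\pm).
\]
Then $\rho$, $P$ and $T$ are smooth functions of $(\Psi,g,\Phi)$. With $\mathbf n$ the outer unit normal of the wall, the slip condition is
\begin{equation}\label{slip}
\bu\cdot\mathbf n=0\qquad\text{for } x'\in\p E.
\end{equation}
The data are $\Xi$, $\Phi$, an exit pressure $P_{ex}$, and a solution $\Psi^-$ of \eqref{euler}, \eqref{slip} in $\N^-=(L_0,L_s+\ell)\times E$. We assume
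\begin{equation}\label{data}
\|\Xi-\bar\Xi\|_{C^{2,\al}(\ol\N)}+\|\Phi-\bar\Phi\|_{C^{1,\al}(\ol\N)}+\|\Psi^--\bar\Psi^-\|_{C^{1,\al}(\ol{\N^-})}+\|P_{ex}-P_e\|_{C^{1,\al}(\ol E)}\le\eps .
\end{equation}
We seek a shock $x_1=\xi(x')$ and a solution $\Psi^+\in C(\ol{\N^+})\cap C^1(\N^+)$ of \eqref{euler}, \eqref{slip} in $\N^+=\{x\in\N:x_1>\xi(x')\}$ such that
\begin{equation}\label{exit}
P^+(L_1,x')=P_{ex}(x').
\end{equation}
On the shock, with $\nu$ the downstream unit normal and $q=\bu\cdot\nu$, we require the Rankine--Hugoniot conditions
\begin{equation}\label{RH}
[\rho q]=0,\qquad[\rho q\bu+P\nu]=0,\qquad\text{and in model (F) also }\ [\rho qB]=0.
\end{equation}

We next define the norms. Fix
\[
0<\al<1,\qquad \frac{1+\al}{2}\le\si<1 .
\]
Let $r=\operatorname{dist}(x',\p E)$. In a collar $\{r<3r_0\}$ we use coordinates $(r,s)$, where $s$ is the arc length parameter of the nearest boundary point. Let $\chi_0(r)\geq 0$ be smooth, equal to $1$ for $r\le r_0$ and to $0$ for $r\ge2r_0$, and let $Z=\chi_0\p_s$. Put $\D=(L_s,L_1)\times E$. The \emph{edge} of $E$ is $\p E$, and the edge of $\D$ is $\{L_s,L_1\}\times\p E$. For $\Omega=E$ or $\D$, let $\Omega_t$ be the set of points of $\ol\Omega$ at distance at least $t$ from the edge, and define
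\begin{align*}
\|f\|_{\X(\Omega)}&=\|f\|_{C^\si(\ol\Omega)}+\|Zf\|_{C^\al(\ol\Omega)}+\sup_{0<t\le1}\Big(t^{1-\si}\sup_{\Omega_t}|\nabla f|+t^{1+\al-\si}[\nabla f]_{\al;\Omega_t}\Big),\\
\|f\|_{\X^1(\Omega)}&=\|f\|_{\X(\Omega)}+\|\nabla f\|_{\X(\Omega)}.
\end{align*}
For $y\in\ol\D$, let $\pi(y)\in\ol E$ be the image of $y'$ under the flow of $\chi_0\p_r$ at time $y_1-L_s$. If $\zeta=\xi-L_s$ is small in $C^1$, then
\begin{equation}\label{Y}
Y(y)=(y_1+\eta(y),y'),\qquad \eta(y)=\frac{L_1-y_1}{L_1-L_s}\,\zeta(\pi(y)),
\end{equation}
is a diffeomorphism of $\ol\D$ onto $\ol{\N^+}$.

\begin{theorem}\label{main}
Consider either model in either reference nozzle, and a background solution with $\Lambda>0$. There are positive constants $\eps_0,\de_*,C_*$, depending only on the background solution, $E$, $\al$ and $\si$, with the following property. If \eqref{data} holds with $\eps\le\eps_0$, then the problem \eqref{euler}, \eqref{slip}, \eqref{exit}, \eqref{RH} has a solution $(\Psi^+,\xi)$ such that:
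\begin{enumerate}[(i)]
\item $\|\xi-L_s\|_{\X^1(E)}\le C_*\eps$. In particular $\xi\in C^{1,\si}(\ol E)\cap C^{2,\al}_{\rm loc}(E)$. The shock is orthogonal to the wall.
\item $\|(\Psi^+-\bar\Psi^+)\circ Y\|_{\X(\D)}\le C_*\eps$. The flow $\Psi^+$ is subsonic, $P^+>P^-$ on the shock, and
\[
\|(B^+-\bar B^+,S^+-\bar S^+)\|_{C^{1,\al}(\ol{\N^+})}+\|\curl\bu^+\|_{C^\al(\ol{\N^+})}\le C_*\eps .
\]
\item It is the only solution with $\|\xi-L_s\|_{\X^1(E)}+\|(\Psi^+-\bar\Psi^+)\circ Y\|_{\X(\D)}\le\de_*$.
\end{enumerate}
If $\Lambda<0$, there is a finite set $\mathcal F\subset(0,\infty)$, depending only on the background solution, such that the same conclusions hold whenever no Neumann eigenvalue of $-h^{-1}\Delta$ on $E$ lies in $\mathcal F$.
\end{theorem}

\begin{remark}
Compared with \cite{WZZ25}, the cross section is an arbitrary smooth domain, the wall is perturbed, and the full system is included. The data need one derivative less, and nothing is required of their normal derivatives on the wall. The assumption $\bar f>0$ on $[L_0,L_1]$ is reduced to $\bar f(L_s)>0$. For the cone, model (F) and $\Phi=0$, Theorem \ref{main} gives the structural stability of the Courant--Friedrichs shock under general three dimensional perturbations, which \cite{LXY13,WXX21} obtained for plane and axisymmetric flows.
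\end{remark}

\begin{remark}
The supersonic flow does not depend on the shock. In \cite{WZZ25} it is obtained beforehand from the inlet data by quoting hyperbolic theory; for smooth characteristic walls see \cite{G90,S96}. We do not revisit that step, and take $\Psi^-$ itself as a datum. Also, a square is not a smooth domain. The data of \cite{WZZ25} reflect to periodic ones, so that their setting corresponds to a flat torus $E$, which has no edge. We do not treat perturbed walls with corners.
\end{remark}

The solutions in \cite{WZZ25,WX23,W25} are $C^{2,\al}$ up to the boundary. In our setting $\si$ may be arbitrarily close to $1$, but $C^1$ regularity fails in general. Let $\II(\mathbf v,\mathbf w)=\mathbf w\cdot\nabla_{\mathbf v}\mathbf n$ be the second fundamental form of the wall, and let $\varkappa=\II(\p_1\Xi,\p_1\Xi)$. Using the background values at $L_s$, put
\[
\mathfrak z=\begin{cases}\bar M_-^4-(\gamma+1)\bar M_-^2-1&\text{in model (F)},\\ (\bar u^--2\bar u^+)(\bar M_-^2-1)-\bar u^+(1-\bar M_+^2)&\text{in model (I)}.\end{cases}
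\]

\begin{proposition}\label{sharp}
In Theorem \ref{main}, let the supersonic flow be irrotational with constant entropy. If $\Psi^+$ is $C^1$ up to the boundary near a point where the shock meets the wall, then at this point
\[
|\mathfrak z\,\varkappa|\le C(\eps^2+|\p_{\mathbf n}\Phi|).
\]
For the cylinder with $\mathfrak z\ne0$, there are arbitrarily small $C^\infty$ perturbations for which $\Psi^+\notin C^1(\ol{\N^+})$.
\end{proposition}

For plane flows in model (F), this obstruction and its exceptional Mach number are classical in gas dynamics \cite{Z58,OZ60}.

The proof of Theorem \ref{main} has three main ingredients. First, the values of $(B,S)$ behind the shock depend on $\nabla\xi$, which is only $C^\si$. However, the only singular second derivative of $\xi$ is $\p_r^2\xi$. Its coefficient in $\nabla(B,S)$ vanishes on the wall, since the shock is orthogonal to the wall. Hence no singularity enters the transport equations (Lemma \ref{key}). Second, the H\"older norm of $\nabla\bu$ on a cross section is integrable in $x_1$, so the streamlines define a $C^{1,\al}$ map. Third, a Clebsch--Weber formula integrates both the vorticity equation and the tangential jump conditions. Differences of velocities can then be estimated in $C^\al$, a norm that does not see the edge.

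Several tools come from earlier work. The reduction to an elliptic equation containing the trace of its unknown on the shock goes back to \cite{LXY13,WX23,WZZ25}; we keep it in divergence form. Transport by a non-Lipschitz field behind a transonic shock was handled in \cite{BF11}, and differential forms were used for this problem in \cite{CY13,LXY16}. The Clebsch--Weber formula is classical \cite{Se59}. Its combination with the Leray projection and an integration by parts, to avoid a loss of derivatives in H\"older spaces, follows Constantin \cite{Co01}.

Section \ref{reform} rewrites the problem on the fixed domain $\D$. Section \ref{iter} solves it by iteration. Proposition \ref{sharp} is proved in the Appendix.

\section{The reformulation of the problem}\label{reform}

We write $\|\cdot\|_\al$ and $\|\cdot\|_{1,\al}$ for H\"older norms up to the boundary. Constants $C$ depend only on the background solution, $E$, $\al$ and $\si$. A background quantity without a sign refers to the subsonic flow.

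\subsection{The Euler system in terms of differential forms}

Let $u=u_i\,dx_i$ and $u^i=g^{ij}u_j$. Let $\langle\cdot,\cdot\rangle$ be the inner product of covectors given by $g^{ij}$, and let $i_u$ denote contraction with $u^i\p_i$. The definition of $B$ gives
\begin{equation}\label{dB}
dB=d\big(\tfrac12|\bu|^2-\Phi\big)+\rho^{-1}dP+T\,dS .
\end{equation}
The 1-form corresponding to $\bu\cdot\nabla\bu$ is $i_udu+\frac12d|\bu|^2$. Hence, for $C^1$ flows with $\rho>0$, \eqref{euler} is equivalent to
\begin{equation}\label{crocco}
\p_i\big(\sqrt{\det g}\,\rho u^i\big)=0,\qquad u^i\p_i(B,S)=0,\qquad i_udu=-dB+T\,dS .
\end{equation}
Indeed, the last equation is the momentum equation, and it implies $u^i\p_iB=Tu^i\p_iS$. The same equivalence holds in model (I), with $S\equiv0$. The slip condition reads $\langle u,dr\rangle=0$.

Let $\be$ denote the collection $(g-\bar g,\Phi-\bar\Phi)$ evaluated at $Y(y)$. On the shock we also include $\Psi^--\bar\Psi^-$ in $\be$. We call a function $Q(y,z,\be)$ a \emph{remainder} if it is smooth for $y\in\ol\Omega$ and $(z,\be)$ near $0$, is determined by the background solution and $E$, and satisfies
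\[
Q(y,0,0)=0,\qquad\p_zQ(y,0,0)=0 .
\]

\subsection{The Rankine--Hugoniot conditions}

The conormal of the shock is $N=dx_1-d\zeta$, and $q=\langle u,N\rangle/|N|$.

\begin{lemma}\label{lemRH}
There is a smooth function $\mathcal H$ such that, near the background values at $L_s$, \eqref{RH} is equivalent to
\begin{equation}\label{RH2}
u^+-u^-\ \text{is a multiple of }N,\qquad[\rho q]=0,\qquad(B^+,S^+)=\mathcal H(\rho^-,B^-,S^-,q^-).
\end{equation}
If the first condition in \eqref{RH2} holds and both flows satisfy \eqref{slip}, then
\begin{equation}\label{perp}
\langle N,dr\rangle=0\qquad\text{for }x'\in\p E .
\end{equation}
\end{lemma}

\begin{proof}
Assume $[\rho q]=0$. Since $j=\rho q>0$, the tangential part of the momentum condition is the first condition in \eqref{RH2}. The number $\frac12|\bu-q\nu|^2-\Phi$ is then the same on both sides, and is a smooth function of $(\rho^-,B^-,S^-,q^-)$. Treat it as a parameter. Then $\rho^+$ is a function of $(q^+,B^+,S^+)$, and $\p_q(\rho q)=\rho(1-q^2/c^2)>0$. So $(j,B,S)$ are local coordinates for the downstream state, and by \eqref{dB}
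\begin{equation}\label{dPi}
d(\rho q^2+P)=q\,dj+\rho\,(dB-T\,dS).
\end{equation}
By the implicit function theorem, $[\rho q^2+P]=0$ determines $B^+$ in model (I), where $S^+=S^-$, and determines $S^+$ in model (F), where $B^+=B^-$. This defines $\mathcal H$. Finally, $u^+-u^-$ is nonzero and is orthogonal to $dr$ on the wall, which gives \eqref{perp}.
\end{proof}

Put $\bb=(b_1,b_2)=(B^+-\bar B^+,S^+-\bar S^+)$. With $N=dx_1-p$, the last condition in \eqref{RH2} has the form $\bb=\mathcal B(x',\zeta,p,\be)$, where $p=d\zeta$. We claim that
\begin{equation}\label{B}
\mathcal B=\bk\zeta+Q^s(x',\zeta,p,\be),\qquad
\bk=\Big(-\frac{\Lambda}{\bar\rho(L_s)},0\Big)\ \text{in (I)},\qquad \bk=\Big(0,\frac{\Lambda}{(\bar\rho\bar T)(L_s)}\Big)\ \text{in (F)},
\end{equation}
with a remainder $Q^s$. To see this, let $\be=0$. Then $q^-=\bar u^-(\xi)+O(|p|^2)$, so there is no linear term in $p$. For $p=0$, the mass flux $j$ equals that of $\bar\Psi^+(\xi)$. By \eqref{bg}, both background flows satisfy $(\bar\rho\bar u^2+\bar P)'=\bar\rho\bar f-2a'\bar\rho\bar u^2/a$, so that $[\bar\rho\bar u^2+\bar P](L_s+\zeta)=\Lambda\zeta+O(\zeta^2)$. Now \eqref{dPi} gives $\bar\rho(b_1-\bar Tb_2)=-\Lambda\zeta+O(\zeta^2)$. Since $b_2=0$ in (I) and $b_1=0$ in (F), \eqref{B} follows.

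\subsection{The problem in a fixed domain and the Clebsch--Weber decomposition}

Let $\Sigma_s$, $\Sigma_e$ and $\Sigma_w$ be the faces $y_1=L_s$, $y_1=L_1$ and $y'\in\p E$ of $\D$. Let $n$ be the Euclidean normal of $\Sigma_w$, and let $\iota(y')=(L_s,y')$. From now on $\dv$ and $\nabla$ are the Euclidean operators in $y$, and $\nabla'=(\p_2,\p_3)$. We use the following properties of $\X$.
\begin{enumerate}[(a)]
\item $\X$ is an algebra, smooth functions act on it by composition, and $C^{1,\al}\subset\X\subset C^\si$. Its closed balls are closed under uniform convergence.
\item Restriction to $\Sigma_s$ or $\Sigma_e$ is bounded from $\X(\D)$ to $\X(E)$.
\item The map $f\mapsto f\circ\pi$ is bounded from $\X(E)$ to $\X(\D)$. Hence $\|\eta\|_{\X^1}\le C\|\zeta\|_{\X^1}$.
\end{enumerate}
Properties (a) and (b) follow from the definition, the Leibniz and chain rules and the Arzel\`a--Ascoli theorem. For (c), near $\{L_s\}\times\p E$ we have $f\circ\pi=f(r+y_1-L_s,s)$. This substitution commutes with $Z$, and $r+y_1-L_s$ is at least the distance to the edge. Elsewhere $\pi$ takes values in a compact subset of $E$.

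Define a 1-form $v$, the transformed velocity $U$ and the mass flux $m$ on $\D$ by
\[
v=Y^*(u^+-\bar u\,dx_1),\qquad U=(DY)^{-1}\,(u^i\circ Y),\qquad m=\det(DY)\,\big(\sqrt{\det g}\,\rho\big)\circ Y\ U .
\]
Set
\[
V=(U^2,U^3)/U^1,\qquad\mathcal D=\p_1+V\cdot\nabla',\qquad \bar\bt(y_1)=\int_{L_s}^{y_1}\frac{(1,-\bar T)}{\bar u}\,dt .
\]
Then $U$ and $V$ are smooth functions of $(y,\eta,\nabla\eta,v,\be)$, and $V$ vanishes when $(\eta,\nabla\eta,v,\be)=0$. The quantities $m$, $P$ and $T$ are smooth functions of these variables and $\bb$.

If $v$, $\bb$ and $\be$ vanish, then $m=(\bar mh,0,0)$ in $\D$ and $P=P_e$ on $\Sigma_e$, whatever $\zeta$ is. So $\eta$ and $\nabla\eta$ do not appear in the linear parts of these quantities. By \eqref{dB}, the first variations of $P$ and $\rho$ with respect to $(v,\bb)$ are $\dot P=-\bar\rho\bar u(v_1-\bar\bt'\cdot\bb)$ and $\dot\rho=\dot P/\bar c^2-\bar\rho b_2/\gamma$. Therefore
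\begin{equation}\label{lin}
\begin{cases}
m^1=h\big(\bar m+d_1(v_1-\bar\bt'\cdot\bb)+\mathbf d_2\cdot\bb\big)+Q^1,\qquad m^j=\bar\rho v_j+Q^j\quad(j=2,3),\\
P=P_e-\bar\rho\bar u\,(v_1-\bar\bt'\cdot\bb)+Q^e\qquad\text{on }\Sigma_e,
\end{cases}
\end{equation}
where the $Q$'s are remainders in $z=(\eta,\nabla\eta,v,\bb)$, and
\[
d_1(y_1)=a^2\bar\rho(1-\bar M^2)>0,\qquad\mathbf d_2(y_1)=a^2\bar\rho\Big(\frac1{\bar u},\,-\frac{\bar T}{\bar u}-\frac{\bar u}{\gamma}\Big).
\]
Let $\mu=-[\bar u](L_s)>0$. By \eqref{B}, in both models
\begin{equation}\label{K}
K(y_1):=-\mathbf d_2(y_1)\cdot\bk/\mu\quad\text{has the sign of $\Lambda$ on }[L_s,L_1].
\end{equation}

The first two conditions in \eqref{RH2} become $\iota^*v=\mu\,d\zeta+\theta$ and $m^1=m^-$, where
\begin{equation}\label{theta}
\begin{aligned}
\theta&=\big(u_1^-(\xi,y')-\bar u^+(\xi)-\mu\big)d\zeta+u_2^-(\xi,y')\,dy_2+u_3^-(\xi,y')\,dy_3,\\
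m^-&=\big(\sqrt{\det g}\,\rho^-\langle u^-,N\rangle\big)(\xi,y')=\bar mh+Q^-.
\end{aligned}
\end{equation}
Both $\theta$ and $Q^-$ are remainders in $(\zeta,\nabla\zeta)$. Moreover $d\theta=(Y\circ\iota)^*du^-$ contains no second derivative of $\zeta$, and
\begin{equation}\label{dtheta}
\|d\theta\|_\al\le C\eps .
\end{equation}
Thus, near the background solution, the transonic shock problem is equivalent to the following one.

\medskip\noindent\textbf{Problem TS.} Find $\zeta\in\X^1(E)$ and $v,\bb\in\X(\D)$ such that
\begin{align}
&\mathcal D\bb=0\ \text{ in }\D,\qquad \bb=\mathcal B(y',\zeta,d\zeta,\be)\ \text{ on }\Sigma_s,\label{TS1}\\
&i_Udv=-db_1+T\,db_2\ \text{ in }\D,\qquad\iota^*v=\mu\,d\zeta+\theta,\label{TS2}\\
&\dv m=0\ \text{ in }\D,\quad m\cdot n=0\ \text{ on }\Sigma_w,\quad m^1=m^-\ \text{ on }\Sigma_s,\quad P=P_{ex}\ \text{ on }\Sigma_e.\label{TS3}
\end{align}
In model (I), \eqref{TS1} forces $b_2\equiv0$.

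To integrate \eqref{TS2}, we introduce $\beta=(\beta_2,\beta_3)$ and $\bt=(\tau_1,\tau_2)$ by
\begin{equation}\label{labels}
\mathcal D\beta=0,\quad\mathcal D\bt=\frac{(1,-T)}{U^1}\quad\text{in }\D,\qquad\beta=y',\quad\bt=0\quad\text{on }\Sigma_s,
\end{equation}
and we set
\begin{equation}\label{W}
W=\beta^*\theta+\bb\cdot d\bt .
\end{equation}
Exterior derivatives are taken in the sense of distributions. On continuous forms with continuous differential, $d$ commutes with pull-back by $C^1$ maps, as one sees by mollification.

\begin{lemma}\label{weber}
Suppose that $\bb,\beta,\bt\in C^1(\ol\D)$ satisfy $\mathcal D\bb=0$ and \eqref{labels}, and that $y\mapsto(y_1,\beta(y))$ is a $C^1$ diffeomorphism of $\ol\D$. Then \eqref{TS2} holds if and only if $v=W+d\phi_0$ for some $\phi_0\in C^1(\ol\D)$ with $\phi_0=\mu\zeta$ on $\Sigma_s$.
\end{lemma}

\begin{proof}
We have $\iota^*W=\theta$ and $dW=\beta^*d\theta+db_1\wedge d\tau_1+db_2\wedge d\tau_2$. Hence $i_UdW=-db_1+T\,db_2$, which proves sufficiency.

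Conversely, assume \eqref{TS2}, and let $w$ be the form $v-W$ written in the coordinates $(y_1,\beta)$. In these coordinates $U$ is a positive multiple of $\p_1$. So $i_Udw=0$ says that $\p_1w_j=\p_jw_1$ for $j=2,3$. Also $w_j=\mu\p_j\zeta$ on $\Sigma_s$. The function $\phi_0=\mu\zeta+\int_{L_s}^{y_1}w_1\,dt$ therefore has distributional differential $w$. Since $w$ is continuous on $\ol\D$, we get $\phi_0\in C^1(\ol\D)$.
\end{proof}

\begin{theorem}\label{thm2}
Under the assumptions of Theorem \ref{main}, there are $\eps_0,\de_0>0$ such that for $\eps\le\eps_0$ Problem TS has exactly one solution with $\|v\|_\X+\|\bb\|_\X+\|\zeta\|_{\X^1}\le\de_0$. It satisfies
\[
\|v\|_{\X}+\|\zeta\|_{\X^1}+\|\bb\|_{1,\al}+\|dv\|_\al\le C\eps .
\]
\end{theorem}

This implies Theorem \ref{main}. Indeed, $DY-I$ is small in the algebra $\X$, so the $\X$ norms of $(v,\bb)$ and of $(\Psi^+-\bar\Psi^+)\circ Y$ are comparable. Also $dv=Y^*du^+$. Subsonicity and $P^+>P^-$ hold by continuity, and the orthogonality is \eqref{perp}.

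\section{The iteration scheme and the proof of Theorem \ref{thm2}}\label{iter}

Let $\eps\le\de\le\de_0$, with $\de_0$ small, and define
\[
\mathcal V_\de=\{(v,\zeta):\ \|v\|_{\X(\D)}+\|\zeta\|_{\X^1(E)}\le\de\},\qquad\|(v,\zeta)\|_{\mathcal W}=\|v\|_\al+\|\zeta\|_{1,\al}.
\]
By (a), $\mathcal V_\de$ is complete for the norm $\|\cdot\|_{\mathcal W}$. Given $(v,\zeta)\in\mathcal V_\de$, we construct a new pair $\mathcal T(v,\zeta)$ in Steps 1--4. Step 5 shows that $\mathcal T$ is a contraction, and Step 6 identifies its fixed points with the solutions of Problem TS. We abbreviate
\[
\de_1=\eps+\de^{1+\si-\al}.
\]

By \eqref{data} we have $\|\be\|_{1,\al}\le C\eps$. For two fronts, the mean value formula in $x_1$ gives $\|\be^1-\be^2\|_\al\le C\eps\|\zeta^1-\zeta^2\|_\al$. If $Q$ is a remainder and $z,z^1,z^2$ are $O(\de)$ in $\X$, then Taylor's formula in the algebras $\X$ and $C^\al$ yields
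\begin{equation}\label{Q}
\begin{aligned}
&\|Q(\cdot,z,\be)\|_\X\le C(\eps+\de^2),\qquad\|\p_zQ(\cdot,z,\be)\|_\X\le C\de,\\
&\|Q(\cdot,z^1,\be^1)-Q(\cdot,z^2,\be^2)\|_\al\le C\de\big(\|z^1-z^2\|_\al+\|\zeta^1-\zeta^2\|_\al\big).
\end{aligned}
\end{equation}

\medskip\noindent\textbf{Step 1.} The Bernoulli function and the entropy on the shock.

An element of $\mathcal V_\de$ need not satisfy \eqref{perp}, so we correct its slope. On $\p E$ let
\[
\kappa(s)=\frac{\langle dx_1-d\zeta,dr\rangle}{\langle dr,dr\rangle},
\]
with the metric evaluated at $(\xi,y')$. This is a smooth function of $(y',\zeta,\nabla\zeta,\be)$ that vanishes for $(\zeta,\nabla\zeta,\be)=0$. Since $Z\nabla\zeta\in C^\al(\ol E)$, we have $\|\kappa\|_{C^{1,\al}(\p E)}\le C\de$. Put
\[
p=d\zeta+\chi_0(r)\kappa(s)\,dr,\qquad\bR_0=Q^s(y',\zeta,p,\be).
\]
Then $\|p\|_\X\le C\de$, and $\tilde N=dx_1-p$ satisfies $\langle\tilde N,dr\rangle=0$ on $\p E$. If \eqref{perp} holds, then $p=d\zeta$.

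\begin{lemma}\label{key}
$\bR_0\in C^{1,\al}(\ol E)$ and $\|\bR_0\|_{1,\al}\le C(\eps+\de^2)$.
\end{lemma}

\begin{proof}
By \eqref{Q} it suffices to work in $\{r\le r_0\}$. Write $p=p_r\,dr+p_s\,ds$ there. Then $p_s=Z\zeta$ has $C^{1,\al}$ norm at most $C\de$. So all arguments of $Q^s$ except $p_r$ are controlled in $C^{1,\al}$. Since $\p_{y'}Q^s$ is again a remainder, the chain rule and \eqref{Q} give
\[
\|\nabla\bR_0-G\,\nabla p_r\|_\al\le C(\eps+\de^2),\qquad G:=\p_{p_r}Q^s,\qquad\|G\|_\si\le C\de .
\]
The function $\mathcal B$ depends on $p$ only through $q^-=\langle u^-,\tilde N\rangle/|\tilde N|$. Therefore
\[
G=\p_q\mathcal H\cdot\Big(-\frac{\langle u^-,dr\rangle}{|\tilde N|}+\frac{\langle u^-,\tilde N\rangle\langle\tilde N,dr\rangle}{|\tilde N|^3}\Big).
\]
Both terms vanish on $\p E$, the first by the slip condition and the second by the choice of $\kappa$. Hence $|G|\le C\de r^\si$. As $2\si-1\ge\al$,
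\[
|G\nabla p_r|\le C\de^2r^{2\si-1}\le C\de^2r^\al .
\]
Take two points at distance $l$, and let $t$ be the larger of their distances to $\p E$. If $l\ge t/2$, the last bound shows that the values of $G\nabla p_r$ differ by at most $C\de^2l^\al$. If $l<t/2$, both points lie in $E_{t/2}$, and the difference is at most
\[
C\de^2\big(l^\si t^{\si-1}+t^\si t^{\si-1-\al}l^\al\big)\le C\de^2t^{2\si-1-\al}l^\al\le C\de^2l^\al.\qedhere
\]
\end{proof}

\medskip\noindent\textbf{Step 2.} The transport equations.

During the iteration $V$ need not be tangent to the wall, so we extend all quantities across it. Continue $(r,s)$ to small $r<0$, let $\varsigma_k(r,s)=(-r/k,s)$, and for a function or a form $w$ set
\begin{equation}\label{ext}
\mathcal E_0w=-3\varsigma_1^*w+4\varsigma_2^*w\qquad\text{for }r<0 .
\end{equation}
Since $-3+4=1$ and $3-4/2=1$, the tangential and the normal components both match at $r=0$. So, for $0<\vartheta<1$, $\mathcal E_0$ is bounded on $C^\vartheta$ forms and on $C^{1,\vartheta}$ functions. It commutes with $d$ on continuous forms with continuous differential. Let $\mathcal E$ be $\mathcal E_0$ followed by multiplication by a fixed cutoff equal to $1$ on $\ol E$.

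We solve all transport equations in the slab $\mathbb L=[L_s,L_1]\times\R^2$. The components of $V$, the sources, $\zeta$, $\bR_0$ and the form $\theta$ are extended by $\mathcal E$ and keep their names. We have $\|V\|_\X\le C\de\le1$.

\begin{lemma}\label{transport}
If $w_0\in C^{1,\al}(\R^2)$ and $f\in\X(\D)$, then the problem $\mathcal Dw=f$, $w(L_s,\cdot)=w_0$ has a unique $C^1$ solution in $\mathbb L$, and
\begin{equation}\label{T1}
\|w\|_{1,\al}\le C(\|w_0\|_{1,\al}+\|f\|_\X).
\end{equation}
Moreover, every $w\in C^{1,\al}(\mathbb L)$ satisfies
\begin{equation}\label{T2}
\|w\|_\al\le C(\|w(L_s,\cdot)\|_\al+\|\mathcal Dw\|_\al).
\end{equation}
\end{lemma}

\begin{proof}
Let $l(t)=\min(t-L_s,L_1-t,1)$. The section $y_1=t$ of $\ol\D$ lies in $\D_{l(t)}$. Thus
\[
\|V(t,\cdot)\|_{C^1(\R^2)}\le Cl(t)^{\si-1},\qquad\|V(t,\cdot)\|_{C^{1,\al}(\R^2)}\le Cl(t)^{\si-1-\al},
\]
and the same bounds hold for $f$, with the factor $\|f\|_\X$. Both are integrable in $t$, because $\si>\al$. Let $\Gamma(t;y)$ solve $\p_t\Gamma=V(t,\Gamma)$, $\Gamma(y_1;y)=y'$. By Gronwall's inequality, $\Gamma$ is unique, Lipschitz in $(t,y)$ and $C^1$ in $y'$. Gronwall's inequality for the equation of $\nabla'\Gamma$ gives
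\[
\|\nabla'\Gamma(t;y_1,\cdot)\|_{C^\al(\R^2)}\le C,\qquad|\nabla'\Gamma(t;y)-I|\le C\Big|\int_t^{y_1}l^{\si-1}\Big|\le C|y_1-t|^\si .
\]
For every $t_0\in[L_s,L_1]$ the solution satisfies
\[
w(y)=w(t_0,\Gamma(t_0;y))+\int_{t_0}^{y_1}f(t,\Gamma(t;y))\,dt .
\]
With $t_0=L_s$, this formula defines $w$, proves \eqref{T2}, and bounds $w(y_1,\cdot)$ in $C^{1,\al}(\R^2)$ by the right side of \eqref{T1}. Differentiating it in $y'$ for general $t_0$, we bound $|\nabla'w(y)-\nabla'w(t_0,y')|$ by the same quantity times $|y_1-t_0|^\al$. Finally, $\p_1w=f-V\cdot\nabla'w\in C^\al$.
\end{proof}

Let $\beta=y'+\tilde\beta$, where $\mathcal D\tilde\beta=-V$ and $\tilde\beta(L_s,\cdot)=0$. Define
\[
\bb=(\bk\zeta+\bR_0)\circ\beta,\qquad\bR=\bb-\bk\zeta(y') .
\]
Compute $T$ with this $\bb$, and let $\bt=\bar\bt+\tilde\bt$, where $\mathcal D\tilde\bt=(1,-T)/U^1-\bar\bt'$ and $\tilde\bt(L_s,\cdot)=0$. Then $\mathcal D\bb=0$, and \eqref{labels} holds. By Lemmas \ref{key} and \ref{transport},
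\begin{equation}\label{est1}
\|\tilde\beta\|_{1,\al}+\|\bb\|_{1,\al}+\|\tilde\bt\|_{1,\al}\le C\de .
\end{equation}
The function $(\nabla\zeta)\circ\beta-\nabla\zeta$ is $O(\de^{1+\si})$ in $C^0$ and $O(\de)$ in $C^\si$. By interpolation it is $O(\de^{1+\si-\al})$ in $C^\al$. Since $\bR=\bk(\zeta\circ\beta-\zeta)+\bR_0\circ\beta$, it follows that
\begin{equation}\label{est2}
\|\bR\|_{1,\al}\le C\de_1 .
\end{equation}

If $V$ is tangent to $\Sigma_w$, then by uniqueness of the characteristics the flow $\Gamma$ preserves $\p E$ and $E$. In that case $(y_1,\beta)$ is a $C^1$ diffeomorphism of $\ol\D$, and Lemma \ref{weber} applies.

\medskip\noindent\textbf{Step 3.} The rotational part of the velocity.

The form $W$ in \eqref{W} is only $C^\al$, but $dW$ is also $C^\al$. We gain a derivative by removing an exact form.

\begin{lemma}\label{reg}
There is a linear operator $\mathcal R$ on the 1-forms of class $C^\al(\ol\D)$ such that:
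\begin{enumerate}[(i)]
\item $\|\mathcal Rw\|_{1,\al}\le C(\|w\|_\al+\|dw\|_\al)$ if $dw\in C^\al(\ol\D)$;
\item $\|\mathcal R(w+d\psi)\|_\al\le C(\|w\|_\al+\|\psi\|_\al)$ if $\psi\in C^{1,\al}(\ol\D)$;
\item if $\iota^*w=0$, then $w-\mathcal Rw=d\psi$ for some $\psi\in C^{1,\al}(\ol\D)$ vanishing on $\Sigma_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply the reflection \eqref{ext} first in $r$ and then across $\Sigma_s$ and $\Sigma_e$. This gives an extension $\mathcal E_1$ to a neighborhood of $\ol\D$ that commutes with $d$. Let $\chi$ be a cutoff supported in this neighborhood and equal to $1$ on $\ol\D$. Identify 1-forms with vector fields, and let
\[
\mathbb P=I-\nabla\Delta^{-1}\dv=-\curl\Delta^{-1}\curl
\]
be the Leray projection in $\R^3$. Set $\mathcal R_0w=\mathbb P(\chi\mathcal E_1w)|_{\ol\D}$ and $\mathcal R=(I-\pi^*\iota^*)\mathcal R_0$.

The Newtonian potential maps $C^\al$ functions with a fixed compact support boundedly into $C^{2,\al}_{\rm loc}$ \cite[Chapter 4]{GT}. So $\mathcal R_0$ is bounded on $C^\al$, and the second formula for $\mathbb P$ gives (i). Since $\mathbb P$ annihilates gradients, $\mathbb P(\chi\mathcal E_1d\psi)=-\mathbb P((\mathcal E_1\psi)\,d\chi)$, which gives (ii). Finally, $w-\mathcal R_0w=d\psi_0$ with $\psi_0\in C^{1,\al}(\ol\D)$. If $\iota^*w=0$, applying $I-\pi^*\iota^*$ gives (iii) with $\psi=\psi_0-\psi_0\circ\iota\circ\pi$.
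\end{proof}

Define
\[
\omega=\beta^*\theta-\pi^*\theta+\bR\cdot d\bar\bt+\bb\cdot d\tilde\bt,\qquad A=\pi^*\theta+\mathcal R\omega .
\]
Then $\iota^*\omega=0$ and $d\omega=\beta^*d\theta-\pi^*d\theta+\sum_i(dR_i\wedge d\bar\tau_i+db_i\wedge d\tilde\tau_i)$. By \eqref{dtheta}, \eqref{Q}, \eqref{est1} and \eqref{est2}, we have $\|\omega\|_\al+\|d\omega\|_\al\le C\de_1$. Lemma \ref{reg}(i) and property (c) give
\begin{equation}\label{est3}
\|A\|_{\X(\D)}\le C\de_1 .
\end{equation}
Since $W=(\bk\cdot\bar\bt')\zeta\,dy_1+\pi^*\theta+\omega$, Lemma \ref{reg}(iii) gives
\begin{equation}\label{WA}
W=(\bk\cdot\bar\bt')\,\zeta\,dy_1+A+d\psi,\qquad\psi\in C^{1,\al}(\ol\D),\quad\psi=0\ \text{ on }\Sigma_s .
\end{equation}

\medskip\noindent\textbf{Step 4.} The potential and the new shock front.

Write $\phi_s(y')=\phi(L_s,y')$. In view of Lemma \ref{weber} and \eqref{WA}, we look for $\mathcal T(v,\zeta)=(v^\sharp,\zeta^\sharp)$ in the form
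\begin{equation}\label{new}
\zeta^\sharp=\phi_s/\mu,\qquad v^\sharp=d\phi+(\bk\cdot\bar\bt')\,\zeta^\sharp dy_1+A .
\end{equation}
In the linear terms of \eqref{lin} we insert $v^\sharp$ and $\bk\zeta^\sharp+\bR$. The remainders are evaluated at the given $(v,\zeta)$ and the function $\bb$ of Step 2. With
\[
\mathcal M\phi=\big(h(d_1\p_1\phi-K\phi_s),\ \bar\rho\,\p_2\phi,\ \bar\rho\,\p_3\phi\big),
\]
the equations \eqref{TS3} then become
\begin{equation}\label{L}
\begin{cases}
\dv(\mathcal M\phi-F)=0&\text{in }\D,\\
(\mathcal M\phi-F)\cdot n=0&\text{on }\Sigma_w,\\
d_1\p_1\phi-K\phi=f_0&\text{on }\Sigma_s,\\
\p_1\phi=f_1&\text{on }\Sigma_e,
\end{cases}
\end{equation}
where
\begin{equation}\label{F}
\begin{aligned}
F^1&=-h\big(d_1(A_1-\bar\bt'\cdot\bR)+\mathbf d_2\cdot\bR\big)-Q^1,&F^j&=-\bar\rho A_j-Q^j\quad(j=2,3),\\
f_0&=(F^1+Q^-)/h,&f_1&=\bar\bt'\cdot\bR-A_1+\frac{Q^e+P_e-P_{ex}}{\bar\rho\bar u}.
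\end{aligned}
\end{equation}
A solution of \eqref{L} is a function in $C^1(\ol\D)$ that satisfies the equation in distributions and the boundary conditions pointwise.

We use two standard facts on equations with a symmetric, uniformly positive coefficient matrix $\mathbb A$; see \cite[Chapters 4 and 5]{L13} and \cite[Section 6.7]{GT}.
\begin{enumerate}[(S1)]
\item On a smooth compact manifold with boundary, let $\mathbb A$ be Lipschitz and $F,f\in C^\vartheta$. An $H^1$ weak solution of $\dv(\mathbb A\nabla\phi-F)-\phi=f$, $(\mathbb A\nabla\phi-F)\cdot n=0$ belongs to $C^{1,\vartheta}$, and $\|\phi\|_{1,\vartheta}\le C(\|F\|_\vartheta+\|f\|_\vartheta)$.
\item Let $\mathbb A$ be smooth. A $C^1$ weak solution of $\dv(\mathbb A\nabla\phi)=f\in C^\al$ is $C^{2,\al}$ in the interior, and up to any smooth boundary portion on which its conormal derivative $k$ is $C^{1,\al}$. Its $C^{2,\al}$ norm on a smaller set is at most $C(\|\phi\|_0+\|f\|_\al+\|k\|_{1,\al})$.
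\end{enumerate}

\begin{proposition}\label{linear}
Let $\Lambda$ and $E$ be as in Theorem \ref{main}, and let $0<\vartheta<1$. For $F,f_0,f_1\in C^\vartheta$, the problem \eqref{L} has exactly one solution, and
\begin{equation}\label{L1}
\|\phi\|_{1,\vartheta}\le C_\vartheta\|(F,f_0,f_1)\|_\vartheta .
\end{equation}
If $F\in\X(\D)$ and $f_0,f_1\in\X(E)$, then
\begin{equation}\label{L2}
\|\phi\|_{\X^1(\D)}\le C\|(F,f_0,f_1)\|_\X .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Uniqueness.} Let the data vanish. Let $e$ be a Neumann eigenfunction, $-\Delta e=\lambda he$ in $E$ with $\lambda\ge0$, and put $X(y_1)=\int_E\phi\,e\,h\,dy'$. Testing \eqref{L} with $e$ times functions of $y_1$, and using the condition on $\Sigma_s$, we obtain
\begin{equation}\label{ode}
d_1X'=K\,X(L_s)+\lambda\int_{L_s}^{y_1}\bar\rho X\,dt,\qquad X'(L_1)=0 .
\end{equation}
Thus $X=X(L_s)X_\lambda$, where $X_\lambda$ solves the first equation with $X_\lambda(L_s)=1$. Since the eigenfunctions are complete, it suffices to show that $X_\lambda'(L_1)\ne0$ for each eigenvalue.

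If $\Lambda>0$, then $K>0$ by \eqref{K}. So $X_\lambda'>0$ as long as $X_\lambda>0$, and hence on all of $[L_s,L_1]$.

If $\Lambda<0$, define $\mathcal F=\{\lambda\ge0:X_\lambda'(L_1)=0\}$. The function $\lambda\mapsto X_\lambda'(L_1)$ is entire, and equals $(K/d_1)(L_1)\ne0$ at $\lambda=0$. For a solution of \eqref{ode}, differentiating the equation, multiplying by $X$ and integrating give
\[
\int(d_1X'^2+\lambda\bar\rho X^2)=X(L_s)\Big(\int KX'-K(L_1)X(L_1)\Big)\le\frac12\int d_1X'^2+C\int X^2 .
\]
So $\mathcal F$ is bounded, and is therefore a finite subset of $(0,\infty)$. By assumption it contains no eigenvalue.

\emph{Existence and \eqref{L1}.} Let $\mathbb A=\operatorname{diag}(hd_1,\bar\rho,\bar\rho)$. We first consider, for data in $C^\vartheta$, the local problem
\begin{equation}\label{L0}
\dv(\mathbb A\nabla\phi-F)-\phi=f,\quad(\mathbb A\nabla\phi-F)\cdot n|_{\Sigma_w}=0,\quad\p_1\phi|_{\Sigma_s}=k_0,\quad\p_1\phi|_{\Sigma_e}=k_1 .
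\end{equation}
It has at most one $C^1$ solution, by the energy identity. Let $J$ be a mollifier on $\R^2$ and $t=y_1-L_s$. The function $t\int(\mathcal Ek_0)(y'-tz)J(z)\,dz$ lies in $C^{1,\vartheta}(\ol\D)$, and its $y_1$ derivative on $\Sigma_s$ is $k_0$. Subtracting a cutoff of it, and the analogous function at $\Sigma_e$, we may assume $k_0=k_1=0$. Next, subtract from $F^1$ the function $F_*$ that is affine in $y_1$ and agrees with $F^1$ on $\Sigma_s\cup\Sigma_e$, and add $\p_1F_*\in C^\vartheta$ to $f$. We may then also assume $F^1=0$ on $\Sigma_s\cup\Sigma_e$.

Now reflect across these two faces, oddly for $F^1$ and evenly for $\mathbb A,F^2,F^3,f$. This gives a conormal problem with Lipschitz coefficients and $C^\vartheta$ data on the smooth manifold $(\R/2(L_1-L_s)\mathbb Z)\times\ol E$. By the Lax--Milgram theorem and (S1), it has a unique solution, which is $C^{1,\vartheta}$. The solution is even about both faces, so $\p_1\phi=0$ on them. Thus \eqref{L0} has a bounded solution operator from $C^\vartheta$ to $C^{1,\vartheta}$.

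Problem \eqref{L} is \eqref{L0} with $F^1$ replaced by $F^1+hK\phi_s$, and with $f=-\phi$, $k_0=(f_0+K\phi_s)/d_1$, $k_1=f_1$. The terms containing $\phi$ are compact from $C^{1,\vartheta}$ to $C^\vartheta$. The Fredholm alternative and uniqueness give existence and \eqref{L1}.

\emph{The tangential derivative.} To prove \eqref{L2}, normalize $\|(F,f_0,f_1)\|_\X=1$. Then $\|\phi\|_{1,\si}\le C$. Let $\varphi_t$ be the flow of $Z$ on $\ol\D$. It fixes $y_1$ and preserves $\Sigma_w$. The Piola transform $\mathcal P_tF=\det(D\varphi_t)(D\varphi_t)^{-1}F\circ\varphi_t$ preserves divergence free fields tangent to $\Sigma_w$. With $\phi^t=\phi\circ\varphi_t$, we have $\mathcal P_t\mathcal M\phi=\mathcal M_t\phi^t$. Here $\mathcal M_t\psi$ is a linear combination of $\nabla\psi$ and $\psi_s$ with coefficients smooth in $(t,y)$, and $\mathcal M_0=\mathcal M$. So $\phi^t$ solves \eqref{L} with the data
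\[
\mathcal P_tF+(\mathcal M-\mathcal M_t)\phi^t,\qquad f_0\circ\varphi_t,\qquad f_1\circ\varphi_t .
\]
Since $f\circ\varphi_t-f=\int_0^t(Zf)\circ\varphi_{t'}\,dt'$, these data differ from $(F,f_0,f_1)$ by $O(|t|)$ in $C^\al$. By \eqref{L1}, $\|\phi^t-\phi\|_{1,\al}\le C|t|$. Hence $\|Z\phi\|_{1,\al}\le C$, and so $\|Z\nabla\phi\|_\al\le C$.

\emph{The weighted bounds.} Let $y^0\in\ol\D$ lie off the edge, and let $R$ be a small fixed multiple of its distance to the edge. Then the ball $B_{2R}(y^0)$ meets at most one face. Let $\phi^0$ be the first order Taylor polynomial of $\phi$ at $y^0$, and $\tilde\phi=\phi-\phi^0$. In $B_{2R}\cap\ol\D$ we have $|\tilde\phi|\le CR^{1+\si}$, $|\nabla\tilde\phi|\le CR^\si$, and
\[
\dv(\mathbb A\nabla\tilde\phi)=\dv\tilde F,\qquad\tilde F=F+(hK\phi_s,0,0)-\mathbb A\nabla\phi^0,\qquad\|\tilde F\|_{\X(\D)}\le C .
\]
If the ball meets a face, let $k$ be the conormal derivative of $\tilde\phi$ there. Then $|k|\le CR^\si$. By the boundary conditions in \eqref{L} and the definition of $\X$, both $\dv\tilde F$ and the tangential gradient of $k$ are $O(R^{\si-1})$, with $C^\al$ seminorms $O(R^{\si-1-\al})$. Applying (S2) to $R^{-1-\si}\tilde\phi(y^0+R\,\cdot)$, we get
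\[
|\nabla^2\phi|\le CR^{\si-1},\qquad[\nabla^2\phi]_\al\le CR^{\si-1-\al}\qquad\text{in }B_R(y^0)\cap\ol\D .
\]
For pairs of points that lie in no such ball, the first bound controls the H\"older quotient. This proves \eqref{L2}.
\end{proof}

By \eqref{data}, \eqref{Q}, \eqref{est2} and \eqref{est3}, the data \eqref{F} are $O(\de_1)$ in $\X$. So \eqref{new} defines $\mathcal T$, and
\begin{equation}\label{self}
\|v^\sharp\|_{\X}+\|\zeta^\sharp\|_{\X^1}\le C_1(\eps+\de^{1+\si-\al}),
\end{equation}
with $C_1\ge1$ independent of $\eps$ and $\de$.

\medskip\noindent\textbf{Step 5.} The contraction estimate.

Take $(v^1,\zeta^1),(v^2,\zeta^2)\in\mathcal V_\de$. In this step the superscripts $1,2$ refer to these two pairs. We write $\triangle f=f^1-f^2$ and $\mathsf w=\|(\triangle v,\triangle\zeta)\|_{\mathcal W}$. The definitions and \eqref{Q} give
\[
\|\triangle\eta\|_{1,\al}+\|\triangle V\|_\al+\|\triangle p\|_\al\le C\mathsf w,\qquad\|\triangle\bR_0\|_\al+\|\triangle\theta\|_\al\le C\de\,\mathsf w .
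\]
Since $\mathcal D\beta=0$ and $\mathcal D\bR=-\bk\,V\cdot\nabla'\zeta$, we have
\[
\mathcal D^1\triangle\beta=-\triangle V\cdot\nabla'\beta^2,\qquad\mathcal D^1\triangle\bR=-\triangle V\cdot\nabla'\bR^2-\bk\,\triangle(V\cdot\nabla'\zeta),
\]
with initial values $0$ and $\triangle\bR_0$. Apply \eqref{T2} to these equations, and then to the analogous equation for $\triangle\tilde\bt$. We obtain
\begin{equation}\label{diff}
\|\triangle\bR\|_\al\le C\de\,\mathsf w,\qquad\|\triangle\beta\|_\al+\|\triangle\bb\|_\al+\|\triangle\tilde\bt\|_\al\le C\mathsf w .
\end{equation}

The form $\triangle\omega$ contains derivatives of $\triangle\beta$ and $\triangle\tilde\bt$, which \eqref{diff} does not control. They can be moved into exact forms. First,
\[
\triangle(\bb\cdot d\tilde\bt)=\triangle\bb\cdot d\tilde\bt^1-\triangle\tilde\bt\cdot d\bb^2+d(\bb^2\cdot\triangle\tilde\bt).
\]
Next, let $\beta^{(t)}=\beta^2+t\triangle\beta$, and write $d\theta^2=\Theta\,dy_2\wedge dy_3$ on $\R^2$. By \eqref{dtheta} and \eqref{Q}, $\|\theta^2\|_\al+\|\Theta\|_\al\le C\de$. Cartan's homotopy formula gives
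\begin{align*}
\triangle(\beta^*\theta)={}&(\beta^1)^*\triangle\theta+\int_0^1\Theta(\beta^{(t)})\big(\triangle\beta_2\,d\beta_3^{(t)}-\triangle\beta_3\,d\beta_2^{(t)}\big)\,dt\\
&+d\int_0^1\sum_{j=2}^3\theta_j^2(\beta^{(t)})\,\triangle\beta_j\,dt .
\end{align*}
By mollification this identity holds in distributions. All its other terms are $C^\al$, so the last integral is a $C^{1,\al}$ function. Consequently
\[
\triangle\omega=w+d\psi_1,\qquad\psi_1\in C^{1,\al}(\ol\D),\qquad\|w\|_\al+\|\psi_1\|_\al\le C\de\,\mathsf w .
\]
By Lemma \ref{reg}(ii), $\|\triangle A\|_\al\le C\de\,\mathsf w$. Together with \eqref{Q} and \eqref{diff}, this yields $\|\triangle(F,f_0,f_1)\|_\al\le C\de\,\mathsf w$. Now \eqref{L1} with $\vartheta=\al$ and \eqref{new} give
\begin{equation}\label{contr}
\|(\triangle v^\sharp,\triangle\zeta^\sharp)\|_{\mathcal W}\le C_2\,\de\,\|(\triangle v,\triangle\zeta)\|_{\mathcal W}.
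\end{equation}

Fix $\de_0$ so small that $C_1\de_0^{\si-\al}\le\frac12$ and $C_2\de_0\le\frac12$, and let $\eps_0\le\de_0/(2C_1)$. For $\de=2C_1\eps$, \eqref{self} and \eqref{contr} show that $\mathcal T$ is a contraction of $\mathcal V_\de$ into itself. It therefore has a fixed point in $\mathcal V_{2C_1\eps}$. By \eqref{contr} with $\de=\de_0$, it has no other fixed point in $\mathcal V_{\de_0}$.

\medskip\noindent\textbf{Step 6.} Fixed points and solutions of Problem TS.

Let $(v,\zeta)$ be the fixed point, and let $\bb$ be as in Step 2. Then $\bk\zeta^\sharp+\bR=\bb$, so \eqref{L} is exactly \eqref{TS3}. In particular $V$ is tangent to $\Sigma_w$, and Lemma \ref{weber} applies. By \eqref{new} and \eqref{WA},
\[
v=W+d(\phi-\psi),\qquad\phi-\psi=\mu\zeta\ \text{ on }\Sigma_s ,
\]
so \eqref{TS2} holds. Thus the first condition in \eqref{RH2} holds, and both flows satisfy the slip condition. By Lemma \ref{lemRH}, $\kappa=0$. The correction in Step 1 is therefore absent, and $\bb=\mathcal B(y',\zeta,d\zeta,\be)$ on $\Sigma_s$. This gives \eqref{TS1}. The estimate in Theorem \ref{thm2} follows from $\de=2C_1\eps$, \eqref{dtheta}, \eqref{est1} and $dv=dW$. After decreasing $\eps_0$, this solution satisfies $\|v\|_\X+\|\bb\|_\X+\|\zeta\|_{\X^1}\le\de_0$.

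Conversely, let $(v,\bb,\zeta)$ be any solution of Problem TS with this bound, and carry out Steps 1--4 for $(v,\zeta)$. Lemma \ref{lemRH} gives $\kappa=0$. Since $V$ is tangent to $\Sigma_w$, the characteristics stay in $\ol\D$, so by \eqref{TS1} the function $\bb$ is the one constructed in Step 2. By Lemma \ref{weber}, $v=W+d\phi_0$ with $\phi_0=\mu\zeta$ on $\Sigma_s$. Put $\phi=\phi_0+\psi\in C^1(\ol\D)$, with $\psi$ from \eqref{WA}. Then
\[
\zeta=\phi_s/\mu,\qquad v=d\phi+(\bk\cdot\bar\bt')\,\zeta\,dy_1+A,
\]
and \eqref{TS3} says that $\phi$ solves \eqref{L} with the data \eqref{F}. By the uniqueness in Proposition \ref{linear}, $(v,\zeta)$ is a fixed point of $\mathcal T$ in $\mathcal V_{\de_0}$. It is therefore the one found above. Theorems \ref{thm2} and \ref{main} are proved. \qed

\section{Appendix}

Here we prove Proposition \ref{sharp}. All derivatives are taken in physical space.

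Suppose that $\Psi^+$ is $C^1$ near a point of the foot of the shock. Then $\nu=-[\bu]/|[\bu]|$ is $C^1$, so the shock is $C^2$ up to the wall there. Write $\bu^\pm=q^\pm\nu+\mathbf w$ on the shock. Along the foot, $\nu\cdot\mathbf n=0$, the vector $\mathbf n$ is tangent to the shock, and $\mathbf w$ is tangent to the foot. The momentum equation and the slip condition give
\begin{equation}\label{A1}
\p_{\mathbf n}P^\pm=\rho^\pm\big(\II(\bu^\pm,\bu^\pm)+\p_{\mathbf n}\Phi\big).
\end{equation}
The tensor $\nabla\bu^-$ and the second fundamental form of the shock are symmetric. Differentiating $\bu^-\cdot\mathbf n=0$ along $\nu$, and $\nu\cdot\mathbf n=0$ along $\mathbf w$, we therefore find
\begin{equation}\label{A2}
\p_{\mathbf n}q^-=\nu\cdot\nabla_{\mathbf n}\bu^-+\mathbf w\cdot\nabla_{\mathbf n}\nu=\mathbf n\cdot\nabla_\nu\bu^-+\mathbf n\cdot\nabla_{\mathbf w}\nu=-\II(\nu,\bu^-+\mathbf w).
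\end{equation}
The normal of the reference wall is constant along its generators, so $\II(\p_1\Xi,\cdot)=O(\eps)$. By Theorem \ref{main}, $\nu=\p_1\Xi+O(\eps)$ and $\mathbf w=O(\eps)$. Hence
\[
\II(\bu^\pm,\bu^\pm)=(\bar u^\pm)^2\varkappa+O(\eps^2),\qquad\p_{\mathbf n}q^-=-\bar u^-\varkappa+O(\eps^2).
\]

Since $S^-$ is constant, the jump conditions give $P^+=\mathcal P(\rho^-,q^-)$ on the shock, with a smooth function $\mathcal P$. Differentiate this relation along $\mathbf n$, and use \eqref{A1}, \eqref{A2} and $\p_{\mathbf n}P^-=(c^-)^2\p_{\mathbf n}\rho^-$. The result is
\begin{equation}\label{A3}
\big(\bar\rho^+(\bar u^+)^2-\dot{\mathcal P}\big)\varkappa=O(\eps^2+|\p_{\mathbf n}\Phi|),\qquad\dot{\mathcal P}:=\bar\rho^-\bar M_-^2\,\p_\rho\mathcal P-\bar u^-\p_q\mathcal P,
\end{equation}
with coefficients evaluated at the background shock.

In model (F), $\mathcal P=\big(2\rho^-(q^-)^2-(\gamma-1)P^-\big)/(\gamma+1)$ and $\bar u^+/\bar u^-=(\gamma-1+2\bar M_-^{-2})/(\gamma+1)$. The coefficient of $\varkappa$ in \eqref{A3} is then $-2\bar\rho^-(\bar c^-)^2\,\mathfrak z/(\gamma+1)$.

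In model (I), let $j=\bar\rho^-\bar u^-$. The variation $(\dot\rho,\dot q)=(\bar\rho^-\bar M_-^2,-\bar u^-)$ changes $j$ by $j(\bar M_-^2-1)$. Varying $[j^2/\rho+P]=0$ gives $(1-\bar M_+^2)\dot{\mathcal P}=j(\bar u^--2\bar u^+)(\bar M_-^2-1)$. The coefficient of $\varkappa$ is then $-j\,\mathfrak z/(1-\bar M_+^2)$. This proves the inequality in both models.

For the example, let $X$ be the Cartesian coordinates and let $t>0$ be small. For $X_1\le L_s+\ell$ put
\[
\bu^-=\big(\bar u^-(X_1)+tX_2,\ t(X_1-L_s),\ 0\big),\qquad S^-=\bar S^-,\qquad\Phi=\tfrac12|\bu^-|^2+\frac{\gamma P^-}{(\gamma-1)\rho^-}-\bar B^- .
\]
Here $\rho^-$ solves the linear equation $\dv(\rho^-\bu^-)=0$, with values on $X_1=L_s$ chosen so that $\Phi=\bar\Phi(L_s)$ on this plane. The flow is irrotational with constant $B$ and $S$, so it solves \eqref{crocco}. Let $\Xi(x)$ be the point with $X_1=x_1$ on the streamline through $(L_s,x')$. Then \eqref{slip} holds. Extend $\Xi-\bar\Xi$ and $\Phi-\bar\Phi$ smoothly to $\ol\N$ with size $O(t)$, and take $P_{ex}=P_e$. Then \eqref{data} holds with $\eps=Ct$.

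On the foot of the shock $x_1-L_s=O(t)$. There the first component of $\mathbf n$ and the derivatives $\p_{X_2}\Phi$, $\p_{X_3}\Phi$ are $O(t^2)$. Therefore
\[
\p_{\mathbf n}\Phi=O(t^2),\qquad\varkappa=-\mathbf n\cdot\p_1^2\Xi=-\frac{t\,\mathbf n_2}{\bar u^-(L_s)}+O(t^2).
\]
If $\mathfrak z\ne0$ and $t$ is small, the inequality just proved fails at every point of the foot with $|\mathbf n_2|\ge\frac12$. So $\Psi^+$ is not $C^1$ up to the boundary near any of these points. \qed

\end{document}
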